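\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ipo}[2]{\langle #1,#2\rangle_1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ran}{Ran}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

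\title[Stable blow-up]{Stable finite time blow-up for the one-dimensional generic and Hamiltonian ABCD systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q35, 35B44}

\begin{document}

\begin{abstract}
Consider the $abcd$ Boussinesq system of Bona, Chen and Saut on the real line, with data in $H^1\times H^1$. We prove that its solutions can blow up in finite time, and that they do so for an open set of data, in two physically admissible regimes. The first one consists of generic systems,
\[
a<0,\qquad -d\le c<0,\qquad 1<b/d<1+\delta_0 .
\]
Every admissible Hamiltonian system with $a,c<0$ is a limit of such systems. The second one consists of Hamiltonian systems,
\[
b=d>0,\qquad a=c,\qquad \tfrac75<a/b<\tfrac75+\delta_0 .
\]
In both regimes the singularity is a pulse of fixed width, close to a BBM solitary wave, which amplifies itself and reaches spatial infinity at the blow-up time $T$. The velocity grows like $(T-t)^{-1}$ and the surface elevation like $(T-t)^{-2}$. The proof combines a bifurcation argument for the profile, virial identities for its spectral stability, and a weighted energy estimate.
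\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting} This paper deals with large solutions of the $abcd$ system
\be\label{abcd}
\begin{aligned}
&(1-b\,\p_x^2)\p_t\eta+\p_x\big(a\,\p_x^2u+u+u\eta\big)=0,\qquad (t,x)\in\R\times\R,\\
&(1-d\,\p_x^2)\p_tu+\p_x\big(c\,\p_x^2\eta+\eta+\tfrac12u^2\big)=0 .
\end{aligned}
\ee
The real unknowns $\eta$ and $u$ are the elevation of the free surface and the horizontal velocity of a shallow layer of water. Bona, Chen and Saut \cite{BCS1,BCS2} derived this family from the water waves problem, and its validity was established in \cite{BCL}. Without surface tension, the parameters are called \emph{admissible} if
\be\label{Conds}
a+b=\tfrac12\big(\theta^2-\tfrac13\big),\qquad c+d=\tfrac12(1-\theta^2),\qquad\text{for some }\theta\in[0,1].
\ee
We work in the two standard well-posed classes
\be\label{class}
b,d>0,\qquad\text{and either}\quad a,c<0\ \ \text{(the \emph{generic} case)}\quad\text{or}\quad a=c>0 .
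\ee
Under \eqref{class}, the linear flow is a bounded group on $H^k\times H^k$, and the nonlinear terms are locally Lipschitz for $k\ge1$. Hence \eqref{abcd} is locally well-posed in $H^1\times H^1$, higher regularity persists, and a solution continues as long as its norm stays bounded \cite{BCS2}. If $b=d$ the system is {\bf Hamiltonian}, with conserved energy
\be\label{Energy}
\frac12\int\big(-a\,u_x^2-c\,\eta_x^2+u^2+\eta^2+u^2\eta\big).
\ee

\subsection{Global existence and blow-up} In the Hamiltonian case with $a,c<0$, the energy controls small solutions, which are therefore global \cite{BCS2}. Their local decay was proved by Kwak, Mu\~noz, Poblete and Pozo \cite{KMPP}, and extended to weaker dispersion and larger regions by Kwak and Mu\~noz \cite{KM}. For $a=b=c=0$ and positive depth, Schonbek \cite{Schonbek} and Amick \cite{Amick} obtained global solutions of any size. For most other parameters, existence is known on the long time scale of the Boussinesq approximation \cite{SX,SWX,Burtea}.

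Can a solution of \eqref{abcd} become singular in finite time? This question is recorded as open in \cite[Section 1.1]{KM}, both for large and for non-Hamiltonian solutions. Simulations by Bona and Chen \cite{BC} suggest that it can; see also \cite{DDLM,KS}. Chen and Liu \cite{CL} gave blow-up criteria for $a=c=d=0$. Bae and Granero-Belinch\'on \cite{BG} proved a conditional result for $b=d=0$ on the torus, under sign hypotheses imposed on the solution during its whole lifespan. The recent account of Maul\'en and Mu\~noz \cite[Section 1.2]{MM} reports no blow-up theorem based on the initial data alone.

The class \eqref{class} presents three specific difficulties.
\begin{itemize}
\item The nonlinear terms gain one derivative, so there is no wave breaking.
\smallskip
\item At large amplitude, the approximate scaling symmetry acts on time and amplitude, but not on space.
\smallskip
\item A localized self-similar solution cannot stay at rest. Indeed, the ansatz $u=(T-t)^{-1}U(x)$, $\eta=(T-t)^{-2}\phi'(x)$ gives $2(\phi-b\phi'')+U\phi'=0$ at main order. By the maximum principle, this equation has no nonzero decaying solution.
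\end{itemize}

\section{New results}

We give an affirmative answer to the question above, by means of self-similar solutions that travel. The change of variables $(t,x)\mapsto(\sqrt d\,t,\sqrt d\,x)$ replaces $(a,b,c,d)$ by $(a/d,b/d,c/d,1)$. Profiles and rates below refer to this normalization, $d=1$.

\begin{definition}[Profile]\label{def:profile}
Let $\ve>0$. A \emph{profile with rate $\ve$} is a nonzero pair of real functions $U,\Ga\in H^\infty(\R)$, with $\Ga\in L^1(\R)$, such that
\begin{align}
(1-\p^2)(\ve U-U')+\big(\Ga+c\Ga''+\tfrac12U^2\big)'&=0,\label{P1}\\
(1-b\p^2)(2\ve\Ga-\Ga')+(U\Ga)'&=0.\label{P2}
\end{align}
\end{definition}

Neither component can vanish identically: test \eqref{P1} with $U$ and \eqref{P2} with $\Ga$.

\begin{definition}[Blow-up with a given profile]\label{def:blowup}
A solution $(u,\eta)\in C([0,T),H^1\times H^1)$, with $T<\infty$, \emph{blows up with profile} $(U,\Ga)$ if there are $x_0\in\R$ and $\kappa>0$ such that, setting
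\be\label{lX}
\ell(t)=\frac1{\ve(T-t)},\qquad X(t)=x_0+\frac1\ve\log\frac T{T-t},
\ee
one has
\be\label{conv}
\big\|\ell^{-1}u(t,\cdot+X(t))-U\big\|_{L^2}+\big\|\ell^{-2}\eta(t,\cdot+X(t))-\Ga\big\|_{H^1}\lesssim(T-t)^\kappa .
\ee
\end{definition}

In particular $\|u(t)\|_{L^2}\sim(T-t)^{-1}$ and $\|\eta(t)\|_{L^\infty}\sim(T-t)^{-2}$, while $X(t)\to+\infty$ as $t\uparrow T$. Let
\[
Q(\xi):=3\sech^2(\xi/2).
\]

\begin{theorem}[Stable blow-up for generic systems]\label{TH1}
There is a universal $\delta_0>0$ with the following property. Assume
\[
a<0,\qquad -d\le c<0,\qquad d<b<(1+\delta_0)d .
\]
Then there are a profile $(U,\Ga)$ and a nonempty open set $\mathcal O\subset H^1\times H^1$ such that every solution of \eqref{abcd} with data in $\mathcal O$ blows up in finite time with profile $(U,\Ga)$. As $b/d\downarrow1$,
\[
\ve^2=\frac5{252}\Big(\frac bd-1\Big)(1+o(1)),\qquad \|U-Q\|_{L^\infty}+\Big\|\frac\Ga\ve-\frac{42}{7-5c/d}\,Q'\Big\|_{L^\infty}\to0 .
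\]
\end{theorem}

\begin{theorem}[Stable blow-up for Hamiltonian systems]\label{TH2}
There is $\delta_0>0$ with the following property. Assume
\[
b=d>0,\qquad a=c,\qquad \frac75<\frac ab<\frac75+\delta_0 .
\]
Then there are a profile $(U,\Ga)$ and a nonempty open set $\mathcal O\subset H^1\times H^1$ such that every solution of \eqref{abcd} with data in $\mathcal O$ blows up in finite time with profile $(U,\Ga)$. If $\ga_*^2=\frac{25}6\big(\frac ab-\frac75\big)$ with $\ga_*>0$, then as $\ga_*\to0$,
\[
\ve=\frac{\ga_*^3}{35}(1+o(1)),\qquad \|U-Q\|_{L^\infty}+\Big\|\frac\Ga{\ga_*}-Q'\Big\|_{L^\infty}\to0 .
\]
\end{theorem}

\begin{remark}[Smooth data]
Being open, $\mathcal O$ contains data in $C_c^\infty\times C_c^\infty$. The corresponding solutions belong to $H^\infty\times H^\infty$ for all $t<T$.
\end{remark}

\begin{remark}[Admissible parameters]
Let $(a,b,c,b)$ be any admissible Hamiltonian system with $a,c<0$, as in \cite{KMPP,KM}. Then $(a-h,b+h,c,b)$ is admissible with the same $\theta$, and Theorem \ref{TH1} applies to it for all small $h>0$. On the Hamiltonian line $b=d$, $a=c=\frac16-b$, which is studied in \cite{KM} for $b>\frac16$, Theorem \ref{TH2} applies for $b$ slightly below $\frac5{72}$.
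\end{remark}

\begin{remark}[Limitations]
We do not settle the Hamiltonian case with $a,c<0$. In Theorem \ref{TH2} the quadratic part of \eqref{Energy} is indefinite. In both theorems the data are large and violate the condition $1+\eta>0$, and $\delta_0$ is not computed.
\end{remark}

Both theorems rest on a criterion valid in the whole class \eqref{class}. Call a profile \emph{spectrally stable} if, for the linearized operator $\cA$ in \eqref{defA} below, the generalized eigenspaces with $\re\la\ge0$ are spanned by the symmetry modes $(U',\Ga')$ and $(U,2\Ga)$.

\begin{theorem}[From profiles to blow-up]\label{TH3}
Assume \eqref{class}, and let $(U,\Ga)$ be a profile.
\begin{enumerate}
\item There are $C_c^\infty$ data whose solution blows up with profile $(U,\Ga)$.
\item If the profile is spectrally stable, the same holds for a nonempty open set of data in $H^1\times H^1$.
\end{enumerate}
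\end{theorem}

Let us describe the mechanism informally. If $u\sim\ell$ and $\eta\sim\ell^2$ with $\ell\gg1$, the term $\p_x(a\p_x^2u+u)$ is of lower order. Without it, \eqref{abcd} has the solutions $\eta=0$, $u=\ell Q(x-\ell t)$. These are solitary waves of the BBM equation with no linear term. Their energy and momentum vanish, so conservation laws do not fix $\ell$. A small component $\eta\propto Q'$ increases $\ell$. When $b$ is slightly larger than $d=1$, this component is itself amplified, and formally
\[
\dddot\ell=\tfrac5{42}(b-1)\,\ell^2\dot\ell ,
\]
which has the solution \eqref{lX}. When $b=d$ this amplification is absent. However, the coupling coefficient $\int Q'(Q'+cQ''')$ vanishes at $c=\frac75$, and near this value a cubic term closes the feedback.

Several tools come from other problems. The bifurcation of self-similar profiles from a solitary wave follows the idea of \cite{MRS,Koch} for slightly supercritical NLS and gKdV. Solitons that escape to infinity in finite time occur for critical gKdV \cite{MMR}. One-sided exponential weights are from \cite{PW,MW}, and the virial identity for a dual variable is an idea of Martel \cite{Martel}. The combination of semigroup decay with a topological argument is as in \cite{Donninger,MRRS}. Here the lower order term loses one derivative and the linearized potential is not compact; both points are handled by Lemma \ref{lem:energy}.

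\subsection*{Organization of this paper} Section \ref{sec:pre} contains notation and a rigidity lemma for the linearized BBM flow. Theorem \ref{TH3} is proved in Section \ref{sec:TH3}. The profiles are constructed in Section \ref{sec:profiles}. Their spectral stability is shown in Section \ref{sec:spec}, which completes the proofs of Theorems \ref{TH1} and \ref{TH2}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation} From now on $d=1$. We write
\[
L=1+c\p^2,\quad M=1+a\p^2,\quad G_b=(1-b\p^2)^{-1},\quad K_b=\p G_b,\quad G=G_1,\quad K=K_1 .
\]
Then \eqref{abcd} reads $u_t=-K(L\eta+\frac12u^2)$, $\eta_t=-K_b(Mu+u\eta)$. The pairings $\ip fg=\int fg$ and $\ipo fg=\ip f{(1-\p^2)g}$ are bilinear. For $\re\la\ge0$, let
\[
R_\la f(\xi)=-\int_\xi^\infty e^{\la(\xi-y)}f(y)\,dy,\qquad\text{so that}\quad\p R_\la=1+\la R_\la .
\]
We shall use
\be\label{Rbounds}
\|R_\la f\|_{L^\infty}\le\|f\|_{L^1},\qquad \|R_\la f\|_{L^r}\le(\re\la)^{-1}\|f\|_{L^r}\quad(1\le r\le\infty).
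\ee
Let $H^k_w=\{f:e^{\xi/2}f\in H^k\}$ and $L^2_w=H^0_w$. On these spaces $R_\la$ inverts $\p-\la$, and its norm is at most $2$.

\subsection{The BBM solitary wave} The function $Q$ solves $(1-\p^2)Q=\frac12Q^2$. With $\cL=1-\p^2-Q$, one has
\[
\cL Q'=0,\qquad\cL Q=-(1-\p^2)Q,
\]
and
\[
N:=\ipo QQ=\frac{144}5,\qquad J_1:=\int Q'^2=\frac{24}5,\qquad J_2:=\int Q''^2=\frac{24}7 .
\]
The operator $\cL:H^2_w\to L^2_w$ has kernel spanned by $Q'$ and range $\{f:\ip f{Q'}=0\}$. By Sturm's theorem, $Q$ and $Q'$ are the first two eigenfunctions of $(1-\p^2)f=\kappa Qf$, with $\kappa=\frac12$ and $\kappa=1$. Therefore, for $f\in H^1$,
\be\label{coer}
\ip f{Q^2}=0\ \Longrightarrow\ \ip{\cL f}{\bar f}\ge0,\quad\text{with equality only for }f\in\mathbb CQ'.
\ee

\subsection{A virial identity for the linearized flow}

\begin{lemma}[No unstable or embedded modes]\label{lem:BBM}
Let $\re\la\ge0$ and $\la\ne0$. If $f\in L^2_w$ solves $(\la-\p)f+K(Qf)=0$, then $f=0$.
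\end{lemma}

\begin{proof}
The function $F=R_0f$ belongs to every $H^k_w$, and solves
\be\label{dual}
\la(1-\p^2)F=\cL F'.
\ee
The characteristic exponents of this ODE at infinity are $\la$ and $\pm1$. Hence $F$ and its derivatives decay like $e^{-\xi}$ at $+\infty$. If $\re\la>0$, they also decay exponentially at $-\infty$. If $\la=i\beta$, then $F=F_0e^{i\beta\xi}$ at $-\infty$, up to an exponentially decaying remainder. In this case we multiply \eqref{dual} by $\bar f$ and take imaginary parts, which shows that
\[
\tfrac\beta2\big(|F|^2-|f|^2\big)+\im(f'\bar f)
\]
is constant. Its limits at $+\infty$ and $-\infty$ are $0$ and $\frac\beta2(1+\beta^2)|F_0|^2$. Thus $F_0=0$, and $F$ decays at both ends in all cases. Testing \eqref{dual} with $Q'$, and then with $Q$, we get
\[
\ip f{Q^2}=0,\qquad\ip F{Q^2}=0 .
\]

Suppose $\re\la>0$. In the identity $\ip{\cL f}{\bar f}=\la\ipo F{\bar F'}$, the left side is real and $\ipo F{\bar F'}$ is purely imaginary. So both vanish. By \eqref{coer}, $\cL f=0$, and \eqref{dual} gives $F=0$.

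Suppose $\la=i\beta$. Then $v=\re(e^{i\beta t}F)$ is a time-periodic solution of $(1-\p^2)v_t=\cL v_\xi$, and $\ip v{Q^2}=0$. Let $\tau=\tanh(\xi/2)$, so that $\tau'=Q/6$ and $\tau Q=-Q'$. Integrating by parts, and using $v_t=v_\xi-G(Qv_\xi)$, we find
\begin{align*}
\frac d{dt}\int\Big(\frac\tau2(v^2+v_\xi^2)+\tau'vv_\xi\Big)&=\int\tau v\,\cL v_\xi+\int\tau'v_\xi v_t\\
&=-\frac16\ip{Qv_\xi}{G(Qv_\xi)}-\int\Big(\frac1{12}Qv_\xi^2+\Big(\frac Q2-\frac{5Q^2}{24}\Big)v^2\Big).
\end{align*}
The first term is nonpositive. Put $y=\xi/2$, $S=\sech y$ and $w=Sv$. The last integral equals
\[
\frac18\int\big(w_y^2+(25-32S^2)w^2\big)dy\ \ge\ \frac18\int\big(w_y^2+(23-30S^2)w^2\big)dy .
\]
The two lowest eigenvalues of $-\p_y^2+23-30S^2$ are $-2$ and $7$, and the ground state is $S^5$. The constraint on $v$ reads $\int S^3w\,dy=0$. Since $(\int S^8)^2=\frac{27}{28}\int S^6\int S^{10}$, the right side is at least $\frac18(7-\frac9{28})\int w^2dy$. Integrating over a period gives $v=0$.
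\end{proof}

\section{From profiles to blow-up: Proof of Theorem \ref{TH3}}\label{sec:TH3}

In this section the profile is fixed, and constants may depend on it and on $a,b,c$.

\subsection{Similarity variables} Given $\ell_0>0$ and $x_0\in\R$, let $T=1/(\ve\ell_0)$, and let $\ell,X$ be as in \eqref{lX}. Set $s=X-x_0$ and $\xi=x-X$. Then $ds/dt=\ell=\ell_0e^{\ve s}$, and $s\to\infty$ as $t\uparrow T$. Write
\[
u=\ell\,(U+v)(s,\xi),\qquad\eta=\ell^2(\Ga+g)(s,\xi),\qquad z=(v,g).
\]
By \eqref{P1}--\eqref{P2}, the system \eqref{abcd} becomes
\be\label{eqz}
z_s=\cA z-\ell^{-2}(0,K_bMv)+F,
\ee
where
\be\label{defA}
\cA(v,g)=\big((\p-\ve)v-K(Lg+Uv),\ (\p-2\ve)g-K_b(Ug+\Ga v)\big)
\ee
and
\be\label{defF}
F=-\big(\tfrac12K(v^2),\ K_b(vg)+\ell^{-2}K_bMU\big).
\ee
Let $\cX_k=H^k\times H^{k+1}$. Since $\cA-\p$ is bounded on each $\cX_k$, the operator $\cA$ generates a group on $\cX_k$, with domain $\cX_{k+1}$. The profile equations give
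\be\label{modes}
\cA(U',\Ga')=0,\qquad\cA(U,2\Ga)=\ve(U,2\Ga)-(U',\Ga').
\ee
We measure $z$ in the norm
\[
\|z\|_\ell^2=\|v\|_{L^2}^2+\ell^{-2}\|v'\|_{L^2}^2+\|g\|_{H^1}^2 .
\]
The value $\ell=\infty$ is allowed, and corresponds to the norm of $\cX_0$.

\subsection{Weighted energy estimate} Define
\[
k_0=\frac\ve{4|c|},\qquad\varphi(\xi)=\exp\Big(-\frac1{bk_0}\int_\xi^\infty|\Ga|\Big),\qquad
E=\int\varphi\Big(k_0^2|v|^2+|g'|^2+\frac a{bc}\ell^{-2}|v'|^2\Big).
\]
Since $\Ga\in L^1$ and $a/c>0$, we have $E+\|z\|_{\cX_{-1}}^2\sim\|z\|_\ell^2$.

\begin{lemma}[Variation of $E$]\label{lem:energy}
Let $z$ solve \eqref{eqz} with an arbitrary source $F$. If $\ell_0$ is large enough, or if $\ell\equiv\infty$, then
\[
\frac{dE}{ds}\le-\ve E+C\big(\|z\|_{\cX_{-1}}^2+\|F\|_\ell^2\big).
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $z$ is smooth. We have
\[
KL=(1+c)K-c\p,\qquad K_bM=\big(1+\tfrac ab\big)K_b-\tfrac ab\p,\qquad\p K_b=\tfrac1b(G_b-1).
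\]
Hence, with $q=g'$,
\begin{align*}
v_s&=(\p-\ve)v+cq+r_1+F_1,\\
q_s&=(\p-2\ve)q+\tfrac ab\ell^{-2}v''+\tfrac1b\Ga v+r_2+F_2',
\end{align*}
where
\[
r_1=-(1+c)Kg-K(Uv),\qquad r_2=\tfrac1b\big(Ug-G_b(Ug+\Ga v)\big)-\ell^{-2}\big(1+\tfrac ab\big)\p K_bv .
\]
These remainders satisfy $\|r_1\|_{L^2}+\ell^{-1}\|r_1'\|_{L^2}+\|r_2\|_{L^2}\lesssim\|z\|_{\cX_{-1}}+\ell^{-1}E^{1/2}$.

We list the other contributions to $\frac12E_s$. The damping terms give at most $-\ve E$. Transport gives at most $-\frac12\int\varphi'(k_0^2|v|^2+|q|^2)$. Since $\varphi'=\varphi|\Ga|/(bk_0)$, this absorbs the term $\frac1b\re\int\varphi\Ga v\bar q$. Next, $k_0^2|c|\int\varphi|vq|\le\frac\ve8E$. Finally, the two top order terms combine into
\[
\frac ab\ell^{-2}\re\int\varphi\,(v'\bar q)'=-\frac ab\ell^{-2}\re\int\varphi'v'\bar q=O(\ell^{-1}E).
\]
The lemma follows from Young's inequality.
\end{proof}

\subsection{Linear decay}

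\begin{lemma}\label{lem:semigroup}
The spectrum of $\cA$ on $\cX_0$ in $\{\re\la\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. The corresponding spectral projection $P$ is bounded from $\cX_{-1}$ to every $\cX_k$. There is $\omega\in(0,\ve/8)$ such that
\[
\|e^{s\cA}(1-P)z\|_{\cX_{-1}}\lesssim e^{-2\omega s}\|z\|_{\cX_{-1}},\qquad s\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\re\la\ge-\ve/4$. If $U$ and $\Ga$ are replaced by zero, $\la-\cA$ is triangular and invertible from $\cX_1$ to $\cX_0$. The terms with $U$ and $\Ga$ are compact from $\cX_1$ to $\cX_0$. So $\la-\cA$ is Fredholm of index zero.

Suppose $(\la-\cA)z=f$. Lemma \ref{lem:energy} with $\ell\equiv\infty$, applied to $e^{\la s}z$, gives the first of the estimates
\[
\|z\|_{\cX_0}\lesssim\|z\|_{\cX_{-1}}+\|f\|_{\cX_0},\qquad|\la|\,\|z\|_{\cX_{-1}}\lesssim\|z\|_{\cX_0}+\|f\|_{\cX_0}.
\]
The second one follows from the equation. Thus the resolvent exists and is uniformly bounded for large $|\la|$ in this half-plane. By the analytic Fredholm theorem, the half-plane contains only finitely many spectral points, and they are eigenvalues of finite multiplicity. Generalized eigenfunctions lie in the domain of every power of $\cA$, hence in every $\cX_k$.

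Choose $\omega$ so that no eigenvalue satisfies $-2\omega\le\re\la<0$. The Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN} states that a semigroup on a Hilbert space decays exponentially if the resolvent of its generator is bounded in the right half-plane. Applied to $\cA+2\omega$ on $\ker P$, it gives the decay estimate on $\cX_0$. For large $\la_0>0$, the map $\la_0-\cA:\cX_0\to\cX_{-1}$ is an isomorphism commuting with the group. It carries $P$ and the estimate to $\cX_{-1}$.
\end{proof}

\subsection{Nonlinear estimates} Let $\mathcal U$ be the space of real elements of $\Ran P$. Fix a Euclidean norm on $\mathcal U$ for which $(\cA y,y)\ge-\frac\omega2|y|^2$. Let $B_r=\{y\in\mathcal U:|y|\le2r\}$.

\begin{proposition}\label{prop:trap}
Let $r>0$ be small enough. Let $y\mapsto(z_0(y),\ell_0(y))$ be continuous from $B_r$ to $(H^1\times H^1)\times[r^{-1},\infty)$, and assume $\|z_0(y)-y\|_{\ell_0(y)}\le r^{3/2}$. Then, for some $y\in B_r$, the solution of \eqref{eqz}--\eqref{defF} with these data exists for all $s\ge0$ and satisfies $\|z(s)\|_\ell\lesssim re^{-\omega s}$.
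\end{proposition}

\begin{proof}
The operator $K$ maps $L^1$ to $L^2$ and $L^2$ to $H^1$. Therefore
\[
\|F\|_\ell+\|\ell^{-2}K_bMv\|_{L^2}\lesssim\|z\|_\ell^2+\ell^{-1}\|z\|_\ell+\ell^{-2}.
\]
Consider an interval $[0,s_1]$ on which
\be\label{boot}
|Pz(s)|\le re^{-\omega s},\qquad\|z(s)\|_\ell\le r^{3/4}e^{-\omega s}.
\ee
There, the right side of the previous estimate is $O(r^{3/2}e^{-\omega s})$. We apply Duhamel's formula in $\cX_{-1}$, treating the last two terms of \eqref{eqz} as sources. Lemma \ref{lem:semigroup} gives $\|z\|_{\cX_{-1}}\lesssim re^{-\omega s}$. Lemma \ref{lem:energy} then gives $\|z\|_\ell\lesssim re^{-\omega s}$. This improves the second bound in \eqref{boot}. Hence the solution exists, and obeys the claimed estimate, as long as the first bound holds.

Let $s_*(y)\ge0$ be the first time at which $|Pz|\ge re^{-\omega s}$, and suppose that it is finite for every $y\in B_r$. If equality holds at $s_*$, then at that time
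\[
\frac d{ds}\big(e^{\omega s}|Pz|\big)\ge\frac\omega2r-Cr^{3/2}>0 .
\]
So $s_*$ is continuous, and $y\mapsto Pz(s_*)/|Pz(s_*)|$ maps $B_r$ continuously to the unit sphere. On $\p B_r$ we have $s_*=0$, and this map is homotopic to $y\mapsto y/|y|$. This contradicts Brouwer's theorem.
\end{proof}

\subsection{End of proof of Theorem \ref{TH3}} The conclusion of Proposition \ref{prop:trap} implies \eqref{conv} with $\kappa=\omega/\ve$.

For (1), take $\ell_0=1/r$ and $z_0(y)=\chi\cdot((U,\Ga)+y)-(U,\Ga)$, where $\chi\in C_c^\infty$ is a cutoff equal to one on a large enough interval.

For (2), write $y=\alpha(U,2\Ga)+\beta(U',\Ga')$, and fix $\ell_1\ge2/r$. Consider any data
\[
(u_0,\eta_0)=\big(\ell_1(U+v_0),\,\ell_1^2(\Ga+g_0)\big),\qquad\|(v_0,g_0)\|_{H^1\times H^1}<r^2 .
\]
Use the similarity variables with $\ell_0=\ell_1e^{-\alpha}$ and $x_0=\beta$. Then
\[
z_0(y)=\big(e^\alpha(U+v_0)(\cdot+\beta)-U,\ e^{2\alpha}(\Ga+g_0)(\cdot+\beta)-\Ga\big)=y+O(r^2)
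\]
in $H^1\times H^1$. Proposition \ref{prop:trap} applies, and all values of $y$ describe the same solution of \eqref{abcd}. \qed

\section{Construction of the profiles}\label{sec:profiles}

\subsection{A two-parameter family} We look for $\Ga=\ga\Psi$, and we treat $\mu=c\ga$ and $\delta=b-1$ as unknowns. For $\ve>0$ and $\ga\ne0$, the equations \eqref{P1}--\eqref{P2} follow from
\be\label{fixed}
U=(1+\ve R_\ve)\,G\big(\tfrac12U^2+\ga\Psi+\mu\Psi''\big),\qquad\Psi=(1+2\ve R_{2\ve})\,G_{1+\delta}(U\Psi).
\ee
We add the normalization
\be\label{norm}
\ip{U-Q}{Q'}=\ip{\Psi-Q'}{Q'}=0 .
\ee
Let $\cY_\ve$, for $\ve\ge0$, and $\cY_*$ be the Banach spaces of continuous functions bounded by a multiple of
\[
\min\big(e^{\ve\xi/2},e^{-3\xi/4}\big)\qquad\text{and}\qquad e^{-3|\xi|/4},
\]
respectively. The slow decay at $-\infty$ accommodates the tail that the accelerating wave leaves behind. Direct integration gives
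\be\label{Tbounds}
\|\ve R_\ve\|_{\cY_\ve\to\cY_\ve}+\|\ve R_\ve\|_{\cY_0\to\cY_0}\lesssim1,\qquad\|\ve R_\ve\|_{\cY_*\to\cY_\ve}\lesssim\ve,
\ee
and the same bounds hold for $2\ve R_{2\ve}$. The operators $G_{1+\delta}$ and $\p^2G_{1+\delta}$ are bounded on these spaces, and analytic in $\delta$ near $0$.

\begin{proposition}\label{prop:family}
Let $|\ga|$ and $\ve\ge0$ be small. Then \eqref{fixed}--\eqref{norm} has a unique solution $(U,\Psi,\mu,\delta)$ near $(Q,Q',0,0)$ in $\cY_\ve^2\times\R^2$.
\begin{enumerate}
\item For $\ve=0$, the solution $(U_\ga,\Psi_\ga,\mu_\ga,\delta_\ga)$ is analytic in $\ga$ with values in $\cY_*^2\times\R^2$, together with all its $\xi$-derivatives.
\item For $\ve>0$, the numbers $\mu$ and $\delta$ are continuous in $(\ve,\ga)$, and for all $j\ge0$,
\be\label{close}
\|\p^j(U-U_\ga)\|_{\cY_\ve}+\|\p^j(\Psi-\Psi_\ga)\|_{\cY_\ve}+|\mu-\mu_\ga|+|\delta-\delta_\ga|\lesssim_j\ve .
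\ee
\end{enumerate}
\end{proposition}

\begin{proof}
At $\ve=\ga=0$, the linearization of \eqref{fixed}--\eqref{norm} at $(Q,Q',0,0)$ is
\[
\mathcal T(v,w,\mu,\delta)=\big(G(\cL v-\mu Q'''),\ G(\cL w-Q'v-\delta Q'''),\ \ip v{Q'},\ \ip w{Q'}\big).
\]
On $\cY_*$, the operator $G\cL=1-GQ$ is Fredholm of index zero, with kernel spanned by $Q'$. Since $\ip{Q'''}{Q'}=-J_2\ne0$, the map $\mathcal T$ is invertible on $\cY_*^2\times\R^2$. The analytic implicit function theorem gives (1).

Multiplication by $Q$ or $Q'$ maps $\cY_0$ to $\cY_*$. Thus $\mathcal T$ is the identity on the function components, plus an operator with values in $\cY_*^2\times\R^2$. It follows that $\mathcal T^{-1}$ is bounded on $\cY_\ve^2\times\R^2$, uniformly in $\ve\ge0$. By \eqref{Tbounds}, on the ball of radius $r$ about $(Q,Q',0,0)$, the derivative of the system differs from $\mathcal T$ by $O(r+\ve+|\ga|)$. Also by \eqref{Tbounds}, the solution from (1) solves the system with $\ve>0$ up to an error $O(\ve)$ in $\cY_\ve$. The contraction principle gives the solution, and \eqref{close} for $j=0$.

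The same contraction works in the fixed space $\cY_0$, where the system depends continuously on $\ve>0$ and $\ga$. This proves continuity. The second equation in \eqref{fixed} gains two derivatives on $\Psi$, and then the first one gains two on $U$. The statements on derivatives follow by induction.
\end{proof}

Let $\varrho=\ve+|\ga|$. For $\ve>0$ and every $k$, Proposition \ref{prop:family} gives
\be\label{Ubounds}
\|U-Q\|_{W^{k,\infty}}+\|\Psi-Q'\|_{W^{k,\infty}}\lesssim\varrho,\qquad\|U\|_{W^{k,1}}+\|\Psi\|_{W^{k,1}}\lesssim1,
\ee
and $\|U\Psi-QQ'\|_{W^{k,1}}\lesssim\varrho$. The primitive $\psi=R_0\Psi$ equals $R_{2\ve}G_b(U\Psi)$. Therefore
\be\label{psi}
\psi=Q+R_{2\ve}f_*,\qquad f_*=G_b(U\Psi)-Q'+2\ve Q,\qquad\|f_*\|_{W^{k,1}}\lesssim\varrho .
\ee

\subsection{Momentum and virial identities} Let
\[
I=\ipo U\Psi,\qquad I_\ga=\ipo{U_\ga}{\Psi_\ga},\qquad\Lambda=\ga+\mu\p^2 .
\]

\begin{lemma}\label{lem:ident}
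One has $\delta_\ga=0$ and $I_\ga=2\ip{(\ga+\mu_\ga\p^2)\Psi_\ga}{\Psi_\ga}$. For $\ve>0$,
\be\label{expans}
\mu=\mu_\ga-\frac{42}5\ve+O(\ve\varrho),\qquad I=I_\ga-2N\ve+O(\ve\varrho),\qquad\delta=-\frac{3\ve I}{J_2+O(\varrho)} .
\ee
\end{lemma}

\begin{proof}
The equations \eqref{fixed} imply
\[
(1-\p^2)(\ve U-U')+(\Lambda\Psi+\tfrac12U^2)'=0,\qquad(1-b\p^2)(2\ve\psi-\Psi)+U\Psi=0 .
\]
We test them with the pairs $(U,0)$, $(\Psi,-U')$ and $(2\psi,U)$, and add in each case. This gives
\begin{align}
\ve\ipo UU&=\ip{U'}{\Lambda\Psi},\label{Ia}\\
3\ve I&=\delta\ip{2\ve\Psi-\Psi'}{U''},\label{Ib}\\
I&=2\ip{\Lambda\Psi}\Psi-4\ve\ipo U\psi+\delta\ip{2\ve\psi-\Psi}{U''}.\label{Ic}
\end{align}
The same identities hold for $\ve=0$, where $\psi$ is bounded and $U,\Psi$ decay exponentially. Since $\ip{\Psi'}{U''}=J_2+O(\varrho)$, \eqref{Ib} gives $\delta_\ga=0$ and the formula for $\delta$. Then \eqref{Ic} gives the formula for $I_\ga$, and also $I=O(\varrho)$ and $\delta=O(\ve\varrho)$.

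By \eqref{close}, any pairing of derivatives of $U$ and $\Psi$ differs by $O(\ve)$ from its value at $\ve=0$. By \eqref{Ubounds} and \eqref{psi}, both $\ipo UU$ and $\ipo U\psi$ equal $N+O(\varrho)$. Subtracting from \eqref{Ia} and \eqref{Ic} their versions at $\ve=0$, we get
\[
N\ve=-J_2(\mu-\mu_\ga)+O(\ve\varrho),\qquad I-I_\ga=-2J_2(\mu-\mu_\ga)-4N\ve+O(\ve\varrho).
\]
Since $N/J_2=42/5$, this proves \eqref{expans}.
\end{proof}

\subsection{The cubic coefficient}

\begin{lemma}\label{lem:cubic}
One has $\mu_\ga=\frac75\ga+\frac{12}{25}\ga^3+O(\ga^5)$ and $I_\ga=\frac{288}{175}\ga^3+O(\ga^5)$.
\end{lemma}

\begin{proof}
By uniqueness, $U_{-\ga}(\xi)=U_\ga(-\xi)$ and $\Psi_{-\ga}(\xi)=-\Psi_\ga(-\xi)$, and $\mu_\ga$, $I_\ga$ are odd in $\ga$. Write
\[
U_\ga=Q+\ga U_1+\ga^2U_2+\cdots,\quad\Psi_\ga=Q'+\ga\Psi_1+\ga^2\Psi_2+\cdots,\quad\mu_\ga=c_0\ga+c_2\ga^3+\cdots,
\]
where $U_1$ is odd and $\Psi_1$ is even. With $L_0=1+c_0\p^2$, the equations are
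\begin{gather*}
\cL U_1=L_0Q',\qquad\cL U_2=\tfrac12U_1^2+L_0\Psi_1,\qquad\cL U_3=U_1U_2+L_0\Psi_2+c_2Q''',\\
\cL\Psi_1=U_1Q',\qquad\cL\Psi_2=U_1\Psi_1+U_2Q' .
\end{gather*}
Testing the first one with $Q'$ gives $c_0=J_1/J_2=\frac75$. Put
\[
A=\ip{L_0\Psi_1}{\Psi_1},\qquad B=\int U_1^2\Psi_1,\qquad\Theta=A+B .
\]
The symmetry of $\cL$ gives $\ip{U_2}{U_1Q'}=A+\frac12B$ and $\ip{L_0Q'}{\Psi_2}=A+\frac32B$. Testing the equation for $U_3$ with $Q'$, and using Lemma \ref{lem:ident}, we obtain
\[
c_2J_2=2\Theta,\qquad I_\ga=2\ga^3\big(-c_2J_2+A+2A+3B\big)+O(\ga^5)=2\Theta\ga^3+O(\ga^5).
\]
It remains to show that $\Theta=\frac{144}{175}$.

Translating $(U_\ga,\Psi_\ga)$ by a multiple of $\ga$ adds a multiple of $Q'$ to $U_1$, and changes neither $\mu_\ga$ nor $I_\ga$. So we may use any odd solution $U_1$. Let $q=\sech^2(\xi/2)$, $\tau=\tanh(\xi/2)$ and $f=\log q$. Then $\tau^2=1-q$, and
\[
(q^n)'=-n\tau q^n,\qquad f'=-\tau,\qquad(\tau q^n)'=(n+\tfrac12)q^{n+1}-nq^n .
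\]
By differentiation one checks that $U_1=\frac{18}5q\tau f$ and $\Psi_1=\frac{18}5h$, where
\[
h=\big(\tfrac32q^2-q\big)f-\xi q\tau+\tfrac{37}{12}q-\tfrac{27}8q^2,\qquad\cL h=-3q^2\tau^2f .
\]
Consequently,
\[
\Theta=\Big(\frac{18}5\Big)^2\int\Big[\Big(\frac{12}5-\frac{21}5q\Big)h^2+\Big(\frac{21}5f+\frac{18}5f^2\Big)q^2\tau^2h\Big].
\]
We lower the powers of $f$ and $\xi$ by means of the following rules, where $\Pi$ is a polynomial in $q$ without constant term:
\begin{gather*}
\int(\tau\Pi)'f^k=k\int(1-q)\Pi f^{k-1},\qquad\int\xi^2(\tau\Pi)'=-2\int\xi\tau\Pi,\\
\int\xi\tau q^nf^k=\frac1n\int q^nf^k-\frac kn\int\xi\tau q^nf^{k-1}.
\end{gather*}
The polynomial coefficients of $f^3$, $f^2$, $f$ and $\xi^2$ that arise successively are of the form $(\tau\Pi)'$, with $\Pi$ equal to
\[
\tfrac65(q^3-q^4),\qquad-\tfrac65q^2-\tfrac3{10}q^3,\qquad\tfrac{37}5q^2-\tfrac{73}4q^3+\tfrac{63}5q^4,\qquad\tfrac65(q^3-q^2),
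\]
respectively. What remains is
\[
\int\Big(\frac{1369}{60}q^2-\frac{8029}{80}q^3+\frac{5503}{40}q^4-\frac{19341}{320}q^5\Big)=\frac4{63},
\]
because $\int q^n=\frac83,\frac{32}{15},\frac{64}{35},\frac{512}{315}$ for $n=2,3,4,5$. Thus $\Theta=\frac{324}{25}\cdot\frac4{63}=\frac{144}{175}$.
\end{proof}

\subsection{Choice of the parameters}

\begin{proposition}[Existence of profiles]\label{prop:exist}
The family of Proposition \ref{prop:family} contains a profile, with $\ve,\ga>0$, in each of the following cases.
\begin{enumerate}
\item[(G)] $c\in[-1,0]$, and $b-1>0$ is small, uniformly in $c$. Here
\[
b-1=\frac{252}5\ve^2+O(\ve^3),\qquad\ga=\frac{42\,\ve}{7-5c}+O(\ve^2).
\]
\item[(H)] $b=1$, and $c-\frac75>0$ is small. Here
\[
c-\frac75=\frac6{25}\ga^2+O(\ga^3),\qquad\ve=\frac{\ga^3}{35}+O(\ga^4).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We must solve $\mu(\ve,\ga)=c\ga$ and $\delta(\ve,\ga)=b-1$. We use the Poincar\'e--Miranda theorem: two continuous functions on a rectangle have a common zero if the first one has opposite signs on one pair of opposite sides, and the second one on the other pair.

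For (G), let $\ve_0^2=\frac5{252}(b-1)$, and take $\ve\in[\ve_0/2,2\ve_0]$ and $\ga\in[\ve_0,50\ve_0]$. By Lemmas \ref{lem:ident} and \ref{lem:cubic},
\[
\delta=\tfrac{252}5\ve^2+O(\ve_0^3),\qquad\mu-c\ga=\big(\tfrac75-c\big)\ga-\tfrac{42}5\ve+O(\ve_0^2).
\]
So $\delta-(b-1)$ changes sign between the endpoints in $\ve$, and $\mu-c\ga$ changes sign between the endpoints in $\ga$.

For (H), let $\kappa=c-\frac75$ and $\ve=e\ga^3$, with $e\in[\frac1{40},\frac1{30}]$ and $\ga^2\in[\kappa,9\kappa]$. Then
\[
I=2N\big(\tfrac1{35}-e\big)\ga^3+O(\ga^4),\qquad\frac\mu\ga-c=\big(\tfrac{12}{25}-\tfrac{42}5e\big)\ga^2-\kappa+O(\ga^3).
\]
The numbers $\delta$ and $-I$ have the same sign, and $\frac{12}{25}-\frac{42}5e\in[0.2,0.27]$. So $\delta$ changes sign between the endpoints in $e$, and $\mu/\ga-c$ changes sign between the endpoints in $\ga$.

In both cases, the asymptotics follow by evaluating these formulas at the common zero.
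\end{proof}

\section{Spectral stability: Proof of Theorems \ref{TH1} and \ref{TH2}}\label{sec:spec}

In view of Theorem \ref{TH3}, Proposition \ref{prop:exist} and \eqref{Ubounds}, it suffices to prove the following.

\begin{proposition}\label{prop:spec}
If $\ga$ is small enough, the profiles of Proposition \ref{prop:exist} are spectrally stable.
\end{proposition}

\subsection{Preliminaries} In this section all constants are uniform as $\ga\to0$. In both cases (G) and (H),
\[
\ga^3\lesssim\ve\lesssim\ga,\qquad\delta=O(\ve^2).
\]
Let $\phi=\ga\psi$, so that $\phi'=\Ga$. The integrated form of \eqref{P2} is
\be\label{P2i}
(1-b\p^2)(2\ve\phi-\Ga)+U\Ga=0 .
\ee
By \eqref{psi} and \eqref{Rbounds}, for every $k$,
\be\label{phi}
\phi=\ga Q+R_{2\ve}f_0,\qquad\|f_0\|_{W^{k,1}}+\|\phi-\ga Q\|_{W^{k,\infty}}+\|\Ga-\ga Q'\|_{W^{k,1}}\lesssim\ga^2 .
\ee

Generalized eigenfunctions of $\cA$ with $\re\la\ge0$ solve linear ODE systems whose characteristic exponents at $+\infty$ are $\pm1$, $\pm b^{-1/2}$, $\la+\ve$ and $\la+2\ve$. Being square integrable, they are $O(e^{-3\xi/4})$ as $\xi\to+\infty$, together with their derivatives. So they belong to $H^k_w\times H^k_w$ for all $k$.

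Suppose that Proposition \ref{prop:spec} fails along a sequence with $\ga\to0$. By \eqref{modes}, $\cA$ acts on the quotient of $\Ran P$ by the symmetry modes, and it has an eigenvector there. Thus there are $\la$ with $\re\la\ge0$, scalars $\alpha,\sigma$, and $(v,g)\in\Ran P$ outside the span of the symmetry modes, such that
\[
(\cA-\la)(v,g)=\alpha(U,2\Ga)-\sigma(U',\Ga').
\]
Set
\[
\la_1=\la+\ve,\qquad\la_2=\la+2\ve,\qquad\nu=|\la|+\ve,\qquad p=R_0g .
\]
The equations become
\begin{align}
(1-\p^2)(\la_1v-v'+\alpha U-\sigma U')+(Lg+Uv)'&=0,\label{L1}\\
(1-b\p^2)(\la_2p-g+2\alpha\phi-\sigma\Ga)+Ug+\Ga v&=0.\label{L2}
\end{align}
We shall estimate $(v,g)$ first near the pulse and then along its tail. A contradiction will follow from the linearized momentum, energy and virial identities.

\subsection{Weighted estimates}

\begin{lemma}\label{lem:small}
One has $\nu\to0$ as $\ga\to0$.
\end{lemma}

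\begin{proof}
The number $\la$ is an eigenvalue of $\cA$. A corresponding eigenfunction $(v_*,g_*)$ satisfies
\[
v_*=R_{\la_1}K(Lg_*+Uv_*),\qquad g_*=R_{\la_2}K_b(Ug_*+\Ga v_*).
\]
For $\re\zeta\ge0$, the operator $R_\zeta KQ$ is compact on $H^k_w$ and continuous in $\zeta$. Its norm tends to $0$ as $|\zeta|\to\infty$, since the symbol of $R_\zeta K$ on the weighted space is $O\big((1+|n|)^{-1}|in-\frac12-\zeta|^{-1}\big)$ at frequency $n$. By Lemma \ref{lem:BBM}, $(1-R_\zeta KQ)^{-1}$ is uniformly bounded for $|\zeta|\ge r$, for any fixed $r>0$. If $|\la|\ge r$ and $\ga$ is small, \eqref{Ubounds} therefore gives
\[
\|v_*\|_{L^2_w}\lesssim_r\|g_*\|_{H^1_w},\qquad\|g_*\|_{H^1_w}\lesssim_r\ga\big(\|g_*\|_{H^1_w}+\|v_*\|_{L^2_w}\big).
\]
This is impossible.
\end{proof}

\begin{lemma}\label{lem:core}
After adding symmetry modes to $(v,g)$ and multiplying by a constant, one has
\be\label{core}
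\|v\|_{H^2_w}+|\sigma|\lesssim1,\qquad\|g-Q'\|_{H^2_w}\lesssim\nu+\ga,\qquad|\alpha|\lesssim\frac\ve\ga+\nu,\qquad\nu^2\lesssim\ve+\ga^2,
\ee
and
\be\label{alpha}
N\alpha=\ip{LQ'}{Q'}+O(\nu+\ga).
\ee
\end{lemma}

\begin{proof}
We integrate \eqref{L1} from $+\infty$, and write the system as
\begin{align}
\cL v+(1-\p^2)(\sigma U-\alpha R_0U)&=Lg+(U-Q)v+\la_1(1-\p^2)R_0v,\label{E1}\\
\cL g&=(U-Q)g+\Ga v+\delta g''+(1-b\p^2)(\la_2p+2\alpha\phi-\sigma\Ga).\label{E2}
\end{align}
All error terms in this proof are measured in $L^2_w$ or $H^2_w$.

Let $(V,W)=\p_\ga(U_\ga,\ga\Psi_\ga)$. Then $W=Q'+O(\ga)$ and $\ip W{Q'}=J_1$. Put $c_\ga=\mu_\ga/\ga$. Lemmas \ref{lem:ident} and \ref{lem:cubic} give $c-c_\ga=O(\ve/\ga)$ and $\ga\,\p_\ga c_\ga=O(\ga^2)=O(\ve/\ga)$. Differentiating the equations at $\ve=0$ in $\ga$, and using \eqref{close}, we get
\[
\cL V=LW+(U-Q)V+O(\ve/\ga),\qquad\cL W=(U-Q)W+\Ga V+O(\ve).
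\]
Write $(v,g)=\zeta(V,W)+(\tilde v,\tilde g)$ with $\zeta=\ip g{Q'}/J_1$, so that $\ip{\tilde g}{Q'}=0$. Adding symmetry modes only changes $\alpha$ and $\sigma$ in the equations. Since $U\to Q$ and $\Ga\to0$, we can do so in such a way that $\ip{\tilde v}Q=\ip{\tilde v}{Q'}=0$.

On such functions, the map
\[
(\tilde v,\sigma,\alpha)\mapsto\cL\tilde v+(1-\p^2)(\sigma Q-\alpha R_0Q)=\cL(\tilde v-\sigma Q)-\alpha(1-\p^2)R_0Q
\]
is an isomorphism onto $L^2_w$. Indeed, its pairing with $Q'$ equals $N\alpha$. Set $n=\|\tilde v\|_{H^2_w}+|\alpha|+|\sigma|$. Equations \eqref{E1} and \eqref{E2} now give
\begin{gather*}
n\lesssim\|\tilde g\|_{H^2_w}+(\ve/\ga+\nu)|\zeta|,\\
\cL\tilde g=\la(1-\p^2)p+O\big(\ve|\zeta|+\ga n+\ga\|\tilde g\|_{H^2_w}\big).
\end{gather*}
Hence $\|\tilde g\|_{H^2_w}\lesssim\nu|\zeta|$ and $n\lesssim(\ve/\ga+\nu)|\zeta|$. In particular $\zeta\ne0$, and we normalize $\zeta=1$. This proves the first three bounds in \eqref{core}. Testing \eqref{E1} with $Q'$ gives \eqref{alpha}.

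We now have $\cL\tilde g=\la(1-\p^2)p+O(\ve+\ga\nu)$, with $p=Q+O(\nu+\ga)$. Thus
\[
\tilde g=-\la Q+O(\ve+\ga\nu+\nu^2).
\]
Testing the same equation with $Q'$ gives $\la\ipo gQ=O(\ve+\ga\nu)$. Since $\ipo WQ=O(\ga)$, we conclude that $N\la^2=O(\ve+\ga\nu+\nu^3)$. This is the last bound in \eqref{core}.
\end{proof}

\subsection{Estimates along the tail} Two consequences of \eqref{core} and $\ga^3\lesssim\ve$ will be used:
\be\label{conseq}
\nu^2(\nu+\ga)\lesssim\ve,\qquad|\alpha|\ga^2\lesssim\nu\ga .
\ee
By \eqref{L1},
\be\label{vform}
v=\p R_{\la_1}\mathcal F+\alpha R_{\la_1}U,\qquad\mathcal F:=G(Lg+Uv)-\sigma U .
\ee

\begin{lemma}\label{lem:tail}
One has
\[
\|v\|_{L^\infty}\lesssim1,\qquad\|p-Q\|_{L^\infty}\lesssim\nu+\ga,\qquad\|R_{\la_1}\mathcal F\|_{L^\infty}\lesssim1+\frac{\nu(\nu+\ga)}\ve .
\]
\end{lemma}

\begin{proof}
The numbers $Y=\|v\|_{L^\infty}$ and $Z=\|g-Q'\|_{L^\infty}$ are finite, since $v,g\in H^\infty$. Let $m=\nu+\ga+\ga^2Y$. By \eqref{L2} and \eqref{phi},
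\be\label{peq}
(\p-\la_2)(p-Q)=f_1+2\alpha R_{2\ve}f_0,
\ee
where
\[
f_1=G_b(Ug+\Ga v)-Q'+(\la_2+2\alpha\ga)Q-\sigma\Ga .
\]
We use $Q'=G(QQ')$ and the decompositions
\[
Ug-QQ'=Q(g-Q')+(U-Q)Q'+(U-Q)(g-Q'),\qquad\Ga v=\ga Q'v+(\Ga-\ga Q')v .
\]
The products with $Q$ or $Q'$ are controlled by \eqref{core}. Together with \eqref{Ubounds} and \eqref{phi}, this gives
\[
\|f_1\|_{L^1}\lesssim m+Z,\qquad\|f_1\|_{L^\infty}\lesssim m+\ga Z .
\]
The kernel of $R_{\la_2}R_{2\ve}$ is $(e^{-2\ve y}-e^{-\la_2y})/\la$ for $y\ge0$, understood as a limit if $\la=0$. It is bounded by $C\min(\ve^{-1},|\la|^{-1})\lesssim\nu^{-1}$. So \eqref{peq} and \eqref{conseq} imply $\|p-Q\|_{L^\infty}\lesssim m+Z$.

Equation \eqref{peq} also says that
\[
g=Q'+f_1+f_2,\qquad f_2:=\la_2(p-Q)+2\alpha R_{2\ve}f_0,\qquad\|f_2\|_{L^\infty}\lesssim\nu(m+Z).
\]
Hence $Z\lesssim m+(\ga+\nu)Z$, that is, $Z\lesssim m$.

We insert this decomposition of $g$ in $\mathcal F$. The operator $GL$ is bounded on $L^1$ and on $L^\infty$. In \eqref{Rbounds} we use the $L^\infty$ bound for $f_2$, and the $L^1$ bound for all the other terms. Then
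\[
\|\mathcal F\|_{L^\infty}\lesssim1+m+\ga Y,\qquad\|R_{\la_1}\mathcal F\|_{L^\infty}\lesssim1+m+Y+\frac{\nu m}\ve .
\]
Since $\p R_{\la_1}=1+\la_1R_{\la_1}$, \eqref{vform} and \eqref{conseq} give
\[
Y\lesssim1+(\nu+\ga)Y+\frac{\nu^2m}\ve\lesssim1+(\nu+\ga)Y .
\]
Thus $Y\lesssim1$ and $m\lesssim\nu+\ga$, and the lemma follows.
\end{proof}

In the pairings below, all derivatives can be moved to the profile, whose derivatives are integrable. In particular, Lemma \ref{lem:tail} and \eqref{Ubounds} give
\be\label{Up}
\ipo Up=N+O(\nu+\ga).
\ee

\subsection{End of proof in the generic case} In case (G) we have $\ga\sim\ve\le\nu$. Also $\|\phi\|_{W^{k,1}}\lesssim\ve$, by \eqref{phi} and \eqref{Rbounds}. From \eqref{Ia} and \eqref{alpha},
\be\label{alphaG}
\frac\ve\ga=\frac{\ip{LQ'}{Q'}}N+O(\ve),\qquad\alpha=\frac\ve\ga+O(\nu).
\ee
Consider the linearized momentum
\[
\mathcal I:=\ipo v\Ga+\ipo Ug .
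\]

First, test \eqref{L1} with $\Ga$, \eqref{P1} with $g$, \eqref{L2} with $-U'$, and \eqref{P2i} with $-v'$. In the sum, the cubic terms and the terms containing $L$ cancel. We obtain
\[
(\la+3\ve)\mathcal I+3\alpha\ga I=\delta\ip{\la_2g-g'+2\alpha\Ga-\sigma\Ga'}{U''}+\delta\ip{2\ve\Ga-\Ga'}{v''}.
\]
By Lemma \ref{lem:tail}, the right side equals $-\delta J_2+O(\delta\nu)$. By \eqref{expans} and \eqref{alphaG}, $3\alpha\ga I=-\delta J_2+O(\ve^2\nu)$. Since $|\la+3\ve|\gtrsim\nu$, it follows that
\be\label{Ismall}
|\mathcal I|\lesssim\ve^2 .
\ee

Second, test \eqref{L1} with $2\phi$, \eqref{P1} with $2p$, \eqref{L2} with $U$, and \eqref{P2i} with $v$. The sum is the linearized virial identity
\[
\mathcal I=4\ip{L\Ga}g-4\alpha\ipo U\phi-(\la+4\ve)\ipo Up-(2\la+4\ve)\ipo v\phi-\sigma\ga I+O(\delta).
\]
By Lemma \ref{lem:tail} and \eqref{alphaG}, both $\ip{L\Ga}g$ and $\alpha\ipo U\phi$ equal $\ga\ip{LQ'}{Q'}+O(\ve\nu)$. Moreover, $\ipo v\phi=O(\ve)$ and $\ga I=O(\ve^2)$. With \eqref{Up}, we get
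\[
\mathcal I=-N(\la+4\ve)+O(\nu^2).
\]
Since $\re\la\ge0$ and $\nu\to0$, this gives $|\mathcal I|\gtrsim\nu\ge\ve$, contradicting \eqref{Ismall}. Proposition \ref{prop:spec} in case (G), and Theorem \ref{TH1}, are proved. \qed

\subsection{End of proof in the Hamiltonian case} In case (H) we have $b=1$ and $\ve\sim\ga^3$, and \eqref{core} gives $\nu\lesssim\ga$. The system
\[
u_t=-K(L\eta+\tfrac12u^2),\qquad\eta_t=-K(u\eta)
\]
conserves $\ipo u\eta$ and $\frac12\ip{L\eta}\eta+\frac12\int u^2\eta$. In similarity variables these quantities decay at the exact rates $3\ve$ and $4\ve$, and the profile is a stationary point. Their differentials at the profile are therefore left eigenvectors of $\cA$, with eigenvalues $-3\ve$ and $-4\ve$. So both differentials vanish on $\Ran P$. By \eqref{P1} and \eqref{P2i}, their difference at $(v,g)$ is
\[
0=\ip{L\Ga+\tfrac12U^2-(1-\p^2)U}g+\ip{U\Ga-(1-\p^2)\Ga}v=\ve\big(\ipo Up-2\ipo\phi v\big).
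\]
In view of \eqref{Up}, it is enough to show that $\ipo\phi v=O(\ga)$.

Let $f_3=(1-\p^2)f_0$, so that $\|f_3\|_{L^1}\lesssim\ga^2$. By \eqref{phi} and \eqref{vform},
\[
\ipo\phi v=\ga\ipo Qv-\ip{\p R_{2\ve}f_3}{R_{\la_1}\mathcal F}+\alpha\ip{R_{2\ve}f_3}{R_{\la_1}U}.
\]
The first term is $O(\ga)$. Since $\|\p R_{2\ve}f_3\|_{L^1}\le2\|f_3\|_{L^1}$, Lemma \ref{lem:tail} bounds the second one by $C\ga^2(1+\ga^2/\ve)\lesssim\ga$. For the third one, note that
\[
\Big|\int_{-\infty}^{\min(y,y')}e^{2\ve(\xi-y)}e^{\la_1(\xi-y')}\,d\xi\Big|\le\frac1{|\la+3\ve|}\lesssim\frac1\nu .
\]
By Fubini's theorem and \eqref{conseq}, this term is at most $C|\alpha|\,\|f_3\|_{L^1}\|U\|_{L^1}/\nu\lesssim\ga$.

We have obtained $N=O(\ga)$, a contradiction. Proposition \ref{prop:spec} in case (H), and Theorem \ref{TH2}, are proved. \qed

\end{document}
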